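\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb E}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\begin{center}\Large\bf
The ultraviolet limit of matricial $\Phi^4_4$ quantum field theory:\\
uniqueness, Pfaffian structure and the ordered phase
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf MSC 2010:} 81T08, 81T16, 81T75, 60B20

\begin{abstract}\noindent
We prove that the real self-dual $\Phi^4$ model on four-dimensional Moyal space has a unique ultraviolet limit, at finite deformation parameter and for every coupling $0<\lambda<1/\pi$. The measures and all their moments converge. The limit field is a signed sum of rank-one matrices attached to a Pfaffian point process, whose kernel is characterised by a linear problem without cut-off. Its connected 4-point function does not vanish.

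The result covers the massive phase, the critical point and the whole ordered phase. Beyond the critical window the limit does not depend on the bare mass, so that an interacting scalar field is obtained without tuning the mass.
\end{abstract}

\section{Introduction}

Field theories on Moyal space with self-dual harmonic propagation are matrix models with the covariance of the Kontsevich model. Grosse, Sako and Wulkenhaar solved the planar sector of the cubic model \cite{GSW,GSW2}, in the hope of finding a way into the quartic model in four dimensions. That model is renormalisable \cite{GW04}, and its $\beta$-function vanishes to all orders \cite{DGMR}. It is therefore expected to escape the triviality of ordinary $\phi^4_4$ theory \cite{ADC}.

Its planar 2-point function obeys a closed equation \cite{GW12}, which Grosse, Hock and Wulkenhaar solved in the massive phase \cite{GHW}. The measure itself was constructed in two dimensions by Wang \cite{Wang} and by Song, Weber and Wulkenhaar \cite{SWW}, who state the four-dimensional case as a conjecture.

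\smallskip
In this paper we determine the limit of the four-dimensional measures, with all genera included. Uniform bounds alone would give limit points, which might depend on the sequence of cut-offs. We show that there is only one, and we describe it. We also follow the model through its critical mass. Beyond it the exponent $\alpha=\arcsin(\pi\lambda)/\pi$ of \cite{GHW} is replaced by the other root $1-\alpha$ of $\sin\pi\alpha=\pi\lambda$. The two roots merge at $\lambda=1/\pi$.

\smallskip
The guiding observation is that the low entries of $\Phi$ are carried by the eigenvectors at the two edges of its spectrum. We start from the Pfaffian formula of Borot and Wulkenhaar \cite{BW}. Section~\ref{sec:signs} treats the signs of the eigenvalues. In sections~\ref{sec:planar} and~\ref{sec:ratio} the planar solution serves as a weight for $\bar\partial$-estimates, as obstacle functions do for normal matrices \cite{AHM}. This controls the eigenvectors (section~\ref{sec:vectors}). Uniqueness comes from an energy identity (section~\ref{sec:kernel}) and is transferred to the field in section~\ref{sec:field}. Non-triviality is proved in section~\ref{sec:SD}.

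\section{The setup}

Let $\mathcal H=\bigoplus_{n=1}^\Lambda\mathcal H_n$ with $\dim\mathcal H_n=n$. We write $\Pi_n$ and $\Pi_{\le n}$ for the projections and put $E=\sum n\Pi_n$. Matrix entries refer to an eigenbasis of $E$, with eigenvalues $E_a$ and $E_1=1$. The cut-off $\Lambda$ runs through all integers for which $N=\dim\mathcal H$ is even. On Hermitean matrices consider the probability measure proportional to $e^{-S}d\Phi$, where
\begin{equation}\label{action}
S=\tr\Big(E\Phi^2+\frac\lambda4(\Phi^2-y_*)^2\Big),\qquad \pi\lambda=\sin\pi\alpha,\quad 0<\alpha<\tfrac12 .
\end{equation}
The bare mass squared is proportional to $-y_*$. Section~\ref{sec:planar} defines, from the planar equation alone, counterterms $y_\mu(\Lambda)$, a critical value $y_c=\mathrm{const}\cdot(\Lambda+\frac12)$ and a normalisation $Z$. We consider two cases:
\begin{itemize}
\item[(M)] \emph{Massive phase:} $y_*=y_\mu(\Lambda)$ for a fixed $\mu>0$.
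\item[(O)] \emph{Critical point and ordered phase:} $y_*\ge y_c$ and $(y_*-y_c)\Lambda^{-\alpha/(1-\alpha)}\to\tau\in[0,\infty]$.
\end{itemize}

\begin{thm}\label{main}
Let $0<\lambda<1/\pi$ and $\varphi=Z^{-1/2}\Phi$. In both cases the following holds as $\Lambda\to\infty$.
\begin{enumerate}
\item The entries of $\varphi$ converge jointly in law and with all moments. The limit depends only on $(\lambda,\mu)$, respectively $(\lambda,\tau)$.
\item The limit is $\varphi=\sum_i\sigma_i\psi_i\psi_i^*$. Here $(t_i,\sigma_i)$ is a Pfaffian point process on $\mathbb R\times\{\pm1\}$ with marks $\psi_i\in\mathbb C^{\mathbb N}$. The sum, cut off smoothly in $t_i$, converges entrywise in every $L^p$, $p<\infty$.
\item The connected 4-point function of the limit is not identically zero.
\end{enumerate}
One has $Z\asymp\Lambda^\alpha$ in case {\rm(M)} and for $\tau<\infty$, and $Z\asymp y_*\Lambda^{-\alpha}$ if $y_*-y_c\ge c\Lambda$.
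\end{thm}

Constants $c,C>0$ never depend on $\Lambda$, which is assumed large. We write $\jb\zeta=2+|\zeta|$, and $\Delta(\cdot)$ of a list of numbers is its Vandermonde determinant.

Diagonalise $\Phi=\sum x_iu_iu_i^*$, with random labels and phases, and put
\[
x_i=\sigma_i\sqrt{y_i},\quad t_i=y_*-y_i,\qquad H_{ij}=\frac{y_i+y_j}{y_i-y_j},\quad J_{ij}=\frac{2\sqrt{y_iy_j}}{y_i-y_j},\quad H_{ii}=J_{ii}=0 .
\]
The variables $t$ and $y$ are always related in this way. Schur's identity gives
\begin{equation}\label{schur}
\frac{\Delta(x)^2}{\Delta(y)}=\prod_{i<j}\frac{x_i-x_j}{x_i+x_j}=\Pf(H_{ij}-\sigma_i\sigma_jJ_{ij}).
\end{equation}
The average over the signs is $\Pf H$, which therefore never vanishes. Given the $y_i$, signs and eigenvectors are independent. The signs have weight \eqref{schur}, and the eigenvectors have weight $\exp\sum t_iu_i^*Eu_i$.

Let $f_\zeta(t)=e^{\zeta t-\lambda t^2/4}$. For a multiset $X\subset\mathbb R$ let $V_X$ be spanned by the $t^jf_x$ with $x\in X$ and $j$ below the multiplicity of $x$. We normalise its basis by $\det[V_X](t_1,t_2,\dots)=\det(f_{x}(t_j))/\Delta(X)$, extended by continuity, and identify $E$ with its spectrum. By the Harish-Chandra--Itzykson--Zuber formula the $t_i<y_*$ have density proportional to
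\begin{equation}\label{law}
\det[V_E](t)\,\Pf H\,\prod_i y_i^{-1/2}.
\end{equation}
Integral identities involving $\Pf H$ are first derived with the entries for $|y_i-y_j|<\delta$ set to zero. One then lets $\delta\to0$ by dominated convergence, since the determinant cancels the poles \cite[Lemma 2.1]{BW}.

\section{The signs of the eigenvalues}\label{sec:signs}

In this section the $y_j$ are any even number of distinct positive reals, and $y_*\ge1$. We identify a function of $y$ with its vector of values. Put
\[
k_z(y)=\frac{z+y}{z-y},\quad k_\infty=1,\qquad \mathcal D_r=\{|z-y_*|\le r,\ |\im z|\ge1/r\}\cup\{\infty\}\quad(r\ge1),
\]
and $c_{ij}=J_{ij}(H^{-1})_{ij}$. The identity behind the next lemma is of the type used for Hilbert's inequality in \cite{MV,PL}.

\begin{lem}\label{H}
For $z,w\in\mathcal D_r$,
\[
\sum_jc_{ij}^2\le1,\qquad |k_z^TH^{-1}e_i|^2\le Cr^5\jb{t_i}^2\Big(1+\frac{y_*}{y_i}\Big),\qquad |k_z^TH^{-1}k_w|\le Cy_*r^7 .
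\]
\end{lem}

\begin{proof}
For a real vector $d$ let $F(z)=\sum d_jk_z(y_j)$. Partial fractions give
\begin{equation}\label{square}
F(z)^2=F(\infty)^2+\sum_jd_j^2\frac{4zy_j}{(z-y_j)^2}+2\sum_jd_j(Hd)_jk_z(y_j).
\end{equation}
For $d=H^{-1}e_i$ we have $d_i=0$ and $F(y_i)=1$, and the last sum vanishes. Hence $1=F(\infty)^2+\sum_jc_{ij}^2$. Termwise comparison of \eqref{square} at $z$ and at $y_i$ gives the second bound.

Let $\mathcal A_r$ be the symmetric convex hull of the real and imaginary parts of the $k_w$, $w\in\mathcal D_r$. Let $\beta(r)$ be the supremum of $|g^TH^{-1}g'|$ on $\mathcal A_r\times\mathcal A_r$. Fix $z_0\in[y_*,y_*+1]$ different from all $y_j$. Take $g\in\mathcal A_r$ and $d=H^{-1}g$, and suppose that $F(z_0)=0$. On $\mathcal D_{2r}$ we have $|F|\le2\beta(2r)$, and
\[
\sum_jd_jk_w(y_j)k_z(y_j)=F(\infty)+\frac{z+w}{z-w}\big(F(w)-F(z)\big).
\]
By Cauchy's estimate the last sum in \eqref{square} is thus at most $Cy_*r^2\beta(2r)$ on $\mathcal D_r\cup\{z_0\}$. At $z_0$ the other terms are non-negative, so their sum obeys the same bound. Termwise comparison costs a factor $Cr^5$ and gives $|F|^2\le Cy_*r^7\beta(2r)$ on $\mathcal D_r$.

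Any two elements of $\mathcal A_r$ can be named $g,g'$ so that $(g-\theta g')/2$ satisfies the condition at $z_0$ for some $|\theta|\le1$. Since $H^{-1}$ is skew, it follows that $\beta(r)^2\le Cy_*r^7\beta(2r)$. For fixed $y_j$ the function $\beta$ grows polynomially. Iteration gives $\beta(r)\le Cy_*r^7$.
\end{proof}

\begin{lem}\label{signs}
For vectors $b_i$ in a Hilbert space, an index set $I$ and $i\ne j$,
\[
\E_\sigma\Big\|\sum_{l\in I}\sigma_lb_l\Big\|^{2p}\le C_p\Big(|I|^{1/2}\sum_{l\in I}\|b_l\|^2\Big)^p,\qquad
\E_\sigma\Big\|\sum_l\sigma_lb_l\Big\|^2\ge c_{ij}^2\|b_i-b_j\|^2 .
\]
\end{lem}

\begin{proof}
By Minkowski's inequality it suffices to treat scalars. Odd sign moments vanish. For even $|A|$, \eqref{schur} gives $|\E_\sigma\prod_A\sigma_l|=|\Pf J_A\Pf H_{A^c}/\Pf H|$, a formula familiar from the Haldane--Shastry chain \cite{SP}. Expand $\Pf J_A$ and delete the pairs from $H$ one at a time. Each term becomes a product of numbers $c_{ij}$, each taken in the configuration from which the earlier pairs were deleted. In every configuration $\sum_{i,j\in I}|c_{ij}b_ib_j|\le|I|^{1/2}\sum|b_l|^2$ by Lemma~\ref{H}. Sum from the last pair to the first. Repeated indices contribute powers of $\sum|b_l|^2$. This proves the upper bound.

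Let $\sigma'$ arise by flipping $\sigma_i$ and $\sigma_j$. In $\sqrt{\mathbb P(\sigma)\mathbb P(\sigma')}$ the factors linking $i,j$ to other points cancel. The sum of this quantity over $\sigma_i\ne\sigma_j$ is therefore $\frac12|H_{ij}+J_{ij}||(H^{-1})_{ij}|\ge|c_{ij}|$. The flip changes $\sum\sigma_lb_l$ by $\pm2(b_i-b_j)$, and Cauchy--Schwarz gives the lower bound.
\end{proof}

\section{The planar solution as a weight}\label{sec:planar}

\subsection{The integral equation}

We look for $0\le\epsilon<1$, numbers $L,\gamma\ge0$ with $L\gamma=0$, and a function $\varrho$ increasing from $0$ to $\Lambda+\frac12$ on $[\epsilon,1]$, such that
\begin{equation}\label{R}
R(z):=\frac\lambda2y_*-\gamma+Lz-\lambda\int_\epsilon^1\frac{\varrho(s)\,ds}{z+s}\quad\text{satisfies}\quad R=\varrho\ \text{ on }[\epsilon,1].
\end{equation}
We put $\mu=-R(0)$. For $\epsilon>0$ this is the Fredholm equation of \cite{GHW} with a cut-off. For $p=\varrho'$ it reads
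\begin{equation}\label{p}
p=L+\lambda\tilde Kp,\qquad \tilde Kp(s)=\int_\epsilon^1\Big(\frac1{s+s'}-\frac1{s+1}\Big)p(s')\,ds'=\int_\epsilon^1\frac{\varrho(s')\,ds'}{(s+s')^2},
\end{equation}
and $R(\epsilon)=0$ then fixes $y_*$.

\begin{lem}
For $L=1$ and small $\epsilon\ge0$ there is a solution $p_1\asymp s^{-\alpha}$ with
$p_1=A_\epsilon s^{-\alpha}+O(1+\epsilon^{1-2\alpha}s^{\alpha-1})$ and $A_\epsilon\asymp1$. For $L=\epsilon=0$ there is a solution $p_2\asymp s^{\alpha-1}$ with $p_2=s^{\alpha-1}+O(s^{-\alpha})$.
\end{lem}

\begin{proof}
The operator $K$ with kernel $1/(s+s')$ on $L^2(\mathbb R_+)$ has Mellin symbol $\pi/\sin\pi\nu$ and norm $\pi$. So the positive Neumann series for $p_1$ converges. Both $s^{-\alpha}$ and $s^{\alpha-1}$ are fixed by $\lambda K$. Hence $(1-\lambda\tilde K)s^{-\alpha}\ge c$, which gives $p_1\le Cs^{-\alpha}$.

Extend $p_1$ by zero. Then $e=(1-\lambda K)p_1$ is $O(\epsilon^{-\alpha})$ on $(0,\epsilon)$ and $O(1/\jb s)$ beyond. Mellin inversion gives
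\[
p_1(s)=e(s)+\frac{\tan\pi\alpha}\pi\int_0^\infty\frac{u^{-\alpha}-u^{1+\alpha}}{1-u^2}\Big|_{u=s/s'}\,e(s')\frac{ds'}{s'} .
\]
The kernel is $O(u^{\alpha-1})$, which we use for $s'<\epsilon$. It also equals $u^{-\alpha}(1+O(\min(u,1)))$, which we use for $s'>\epsilon$. This yields the expansion. One iteration of \eqref{p} gives $p_1\ge-\lambda\log(s+\epsilon)-C$, so $A_\epsilon\ge c$. As $p_1\ge1$ is decreasing, $p_1\ge cs^{-\alpha}$.

For $\epsilon=0$ the function $e_2=(1-\lambda\tilde K)s^{\alpha-1}$ is positive and bounded. Put $p_2=s^{\alpha-1}-\sum_{n\ge0}(\lambda\tilde K)^ne_2=\lim_n(\lambda\tilde K)^ns^{\alpha-1}\ge0$. The series is $O(p_1)$, and $p_2$ is positive and decreasing by \eqref{p}.
\end{proof}

In case (M) we take $p=Lp_1$ and $\gamma=0$. Since $\mu/\varrho(1)\asymp\epsilon^{1-\alpha}$, continuity provides $\epsilon$ and $L\asymp\Lambda$ giving the prescribed $\mu$. Any such choice defines $y_\mu\asymp\Lambda$.

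In case (O) we take $\epsilon=\mu=0$ and $p=Lp_1+Bp_2$ with $B\ge0$. The value of $\varrho(1)$ confines $(L,B)$ to a segment. For $\gamma=0$, $y_*$ is affine on it, and we let $y_c$ be its value at $B=0$. To see that it increases with $B$, let $w$ be the difference of the solutions with $L=0$ and with $B=0$. It vanishes at $0$ and $1$ and solves $w+\lambda Kw=\frac\lambda2\delta y_*-Ls$ on $[0,1]$. Pairing the derivative of this equation with $w$ and with $sw$ gives $\int w>0$ and $\int sw>0$. Pairing the equation itself with $w$ then gives $\delta y_*>0$. All larger $y_*$ are reached with $L=0$ and $\gamma>0$.

In every case $y_*\ge c\Lambda$, and on $[\epsilon,1]$
\begin{equation}\label{asym}
sR'(s)\asymp R(s)+\mu,\qquad \varrho(s)=(A_1s^{1-\alpha}+A_2s^\alpha)\big(1+O(s^c+(\epsilon/s)^c)\big).
\end{equation}
Here $A_1=LA_\epsilon/(1-\alpha)$ and $A_2=B/\alpha$, with $B=0$ in case (M). The expansion may be differentiated once.

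\subsection{The domain and its potential}

Let $Q(\zeta)=\max_{t\le y_*}\log|f_\zeta(t)|$. It equals $Q_\infty(\zeta)=(\re\zeta)^2/\lambda$ for $\re\zeta\le\lambda y_*/2$. Put $\xi_*=(1-\alpha)/2$ and $\eta_n=\min(n,\Lambda+1-n)^{-1/2}$. Let $\Gamma_j$ be the union of the discs $|\zeta-x|<jc_0x$ over $\frac12\le x\le\Lambda+\frac12$, with $c_0$ small.

\begin{lem}\label{U}
\begin{enumerate}
\item $R$ maps the right half-plane conformally onto a domain $\Omega$ with $\Gamma_4\subset\Omega\subset\{\re\zeta>-\mu\}$ and $\int_{\partial\Omega}\jb\zeta^{-2}|d\zeta|\le C$.
\item There is a continuous $U\le Q$, equal to $Q$ off $\Omega$, with Laplacian $1_{\Omega^c}\Delta Q+2\pi a\,da|_{[0,\Lambda+1/2]}$. It satisfies $U\le Q-c|\zeta|^2+C$ on $\Gamma_1$ and $U\ge c|\zeta|^2-C$ on $\Gamma_2$.
\item Define $\bar\xi_n\in(0,1)$ by $\pi n\cot\pi\bar\xi_n=U'(n)$. For $2\le n\le\Lambda$ the oscillation of $U'$ on $[n-1,n]$ is $O(n\eta_n)$, and
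\[
-C\frac{\log n}n\le\cot\pi\bar\xi_n\le C\log\frac{2\Lambda}{\Lambda+1-n},\qquad \sum_{j\le n}\frac{\bar\xi_j}j\le\xi_*\log n+C .
\]
\item $\partial\Omega$, $U$ and the $\bar\xi_n$ converge locally to limits depending only on $(\lambda,\mu)$ or $(\lambda,\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
1. $\re R(\mathrm is)$ increases with $|s|$, and $\im R(\mathrm is)$ has the sign of $s$. The boundary curve is therefore simple, and $R$ is univalent. Koebe's theorem and \eqref{asym} give $\Gamma_4\subset\Omega$. For $s>0$, \eqref{R} gives $|R'(\mathrm is)|\le2R'(s)$ and $\sqrt2\,|R(\mathrm is)+\mu|\ge R(s)+\mu$. These bound the integral.

2. In $\Omega$ define $U$ by
\begin{equation}\label{dU}
2\partial U(R(z))=\frac{R(z)+R(-z)}\lambda=-\frac{2\mu}\lambda+\int_\epsilon^1\frac{2z^2}{z^2-s^2}\,\frac{\varrho(s)}s\,ds .
\end{equation}
On $\partial\Omega$ this equals $2\partial Q$, so we can match $U$ with $Q$ to first order there. The jump across $[\epsilon,1]$ is imaginary and produces the stated Laplacian.

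By \eqref{dU}, $\partial U/\partial\im\zeta$ is positive and harmonic in the upper half of $\Omega$. Following a vertical ray to $\partial\Omega$, or to infinity where $U-Q\to0$, gives $U\le Q$. This harmonic function has boundary value $\pi a$ at $a\in[0,\Lambda+\frac12]$. Hence it is at least $cx$ when $|\re\zeta-x|\le c_0x\le\im\zeta\le2c_0x$, which gives the bound on $\Gamma_1$. The lower bound follows on the real axis by integrating the estimates for $U'$ below, and on $\Gamma_2$ by vertical monotonicity.

3. $U'$ is the principal value of \eqref{dU}. Extended by zero, $\varrho$ has Lipschitz constant $C(R(s)+\mu)/s$ on $[s/2,2s]$, apart from the jump at $1$. This gives the upper bound and the oscillation $O(\log n+n/(\Lambda+1-n))$.

Since $\pv\int_0^\infty ds/(z^2-s^2)=0$, the integral is non-negative if $\varrho/s$ is replaced by the decreasing function $1_{[0,1]}(R+\mu)/s$. The difference contributes $O(\log n)$, which gives the lower bound.

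Finally insert \eqref{asym} and use $\pv\int_0^\infty2u^{\kappa-1}(1-u^2)^{-1}du=\pi\cot\frac{\pi\kappa}2$. For $\frac12\le a=R(s)\le c\Lambda$ we get
\begin{equation}\label{Uprime}
U'(a)=\pi A_1s^{1-\alpha}\cot\pi\xi_*+\pi A_2s^\alpha\cot\frac{\pi\alpha}2+O\big(a^{1-c}+a(a/\Lambda)^c\big).
\end{equation}
Thus $\bar\xi_n\le\xi_*+O(n^{-c}+(n/\Lambda)^c)$.

4. It suffices that $\varrho(s_0s)$ converges, where $\varrho(s_0)=1$. Indeed $Ls_0\to0$, and dominated convergence applies to $R(s_0z)-R(0)$ and to \eqref{dU}. In case (O), \eqref{asym} shows that the limit is determined by $\lim BL^{-\alpha/(1-\alpha)}$, a fixed multiple of $\tau$. In case (M), every limit point of $\epsilon p(\epsilon s)$ solves $p=\lambda Kp$ on $[1,\infty)$ and has the form $As^{-\alpha}+O(s^{\alpha-1})$. If $A=0$, such a solution lies in $L^2$ and so vanishes. The limit is therefore unique up to a factor, which $\mu$ fixes.
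\end{proof}

The field renormalisation is
\begin{equation}
Z=y_*Z_0^2,\qquad Z_0=\exp\Big(-\sum_{n=2}^\Lambda\bar\xi_n/n\Big).
\end{equation}
The orders of $Z$ stated in Theorem~\ref{main} follow from \eqref{Uprime}: in the two situations the first, respectively the second term dominates, with summable error.

\subsection{Discrete spectra}

Call a multiset $X\subset[\frac12,\Lambda]$ \emph{admissible} if its counting function differs from that of $E$ by at most a fixed number $k$. Constants may depend on $k$. Put $P_X=\prod_{x\in X}(\zeta-x)$, $\zeta_0=-\mu-1$ and
\[
\Theta_X=U+D_X,\qquad D_X=\log|P_X|-\int_0^{\Lambda+1/2}a\log|\zeta-a|\,da-\mathrm{const},\qquad D_X(\zeta_0)=0 .
\]
The function $\Theta_X$ is subharmonic. In $\Omega$ it equals $\log|\Psi_X|$, where $\Psi_X$ is holomorphic, real on the real axis, and has the zeros $X$.

\begin{lem}\label{Theta}
We have $|D_X|\le C\log\jb\zeta$ off $\Gamma_1$ and $\Theta_X\le Q-c|\zeta|^2+C$ on $\Gamma_1$. For $2\le n\le\Lambda$ and $0<\xi<1$,
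\begin{equation}\label{gap}
e^{\Theta_X(n-\xi)}=|\mathsf p(\xi)|\,\big(e^{-\pi\xi\cot\pi\bar\xi_n}\sin\pi\xi\big)^{(n-2k-1)_+}\,e^{O(n\eta_n)},
\end{equation}
where $\mathsf p$ is a polynomial of bounded degree. Moreover $\Theta_E$ converges locally.
\end{lem}

\begin{proof}
On $[0,\Lambda+\frac12]$ the counting function of $X$ is $a^2/2+a(\frac12-\{a\})+O(1)$. The oscillating term has a primitive $O(\jb a)$. Off $\Gamma_1$ we have $|\zeta-a|\ge c(\jb\zeta+a)$ for $a\ge\frac12$, so partial integration gives $|\nabla D_X|\le C/\jb\zeta$. Integrate along the negative axis and a circle about $0$.

For $\zeta\in\Gamma_1$ with $\im\zeta\ge0$, compare with $\zeta+\mathrm i\jb\zeta$. Replacing $|\zeta-a|$ by $\max(|\zeta-a|,1)$ increases the sum and changes the integral by $O(\jb\zeta)$. One partial integration then gives $D_X\le C\jb\zeta\log\jb\zeta$, and Lemma~\ref{U} applies.

With the digamma function $\digamma=\Gamma'/\Gamma$,
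\[
D_E'(a)=\pi a\cot\pi a+\tfrac12+a\big[\digamma(a)-\log a-\digamma(\Lambda+1-a)+\log(\Lambda+\tfrac12-a)\big].
\]
This gives \eqref{gap} for $X=E$. Its complex version gives the convergence. In $P_X/P_E$, the factors at distance at least $1$ from $[n-1,n]$ together have a bounded logarithmic derivative there. The others are absorbed in $\mathsf p$.
\end{proof}

\section{Ratios of partition functions}\label{sec:ratio}

\subsection{Test functions}

Put $\|f\|_\nu=\max_{j\le\nu}\sup_t\jb t^\nu|f^{(j)}(t)|$ and $\hat\phi(\zeta)=\int\phi f_\zeta\,dt$. We use H\"ormander's theorem \cite[Thm.~4.4.2]{Hor}: for subharmonic $W$ on $\mathbb C$, the equation $\bar\partial u=g$ has a solution with $\int|u|^2e^{-W}(1+|\zeta|^2)^{-2}\le\int|g|^2e^{-W}$.

\begin{lem}\label{test}
Let $X$ be admissible, let $\nu$ be given and let $A$ be large.
\begin{enumerate}
\item For smooth $g$ there is $u$ with $g-u$ entire and
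$\int|u|^2\jb\zeta^Ae^{-2\Theta_X}\le C\int|\bar\partial g|^2\jb\zeta^{A+4}e^{-2\Theta_X}$.
\item An entire $F$ with $\int|F|^2\jb\zeta^Ae^{-2Q}\le1$ equals $\hat\phi$, where $\phi$ is supported in $t\le y_*$ and $\|\phi\|_\nu+\|\phi\sqrt{y/y_*}\|_\nu\le C$.
\item For $x\in[\frac12,\Lambda]\setminus X$ there is $\phi$ annihilating $V_X$, supported in $t\le y_*$, with $\hat\phi(x)=\Psi_X(x)$ and $\|\phi\sqrt{y/y_*}\|_\nu\le\jb x^C$.
\item There is $h_x$ with $h_x-f_x\in V_X$ on $t\le y_*$ and $\|h_x\|_\nu\le\jb x^Ce^{\Theta_X(x)}$.
\end{enumerate}
\end{lem}

\begin{proof}
1. On $\re\zeta<-\mu$ we have $\Delta\Theta_X=2/\lambda$. Subtract from $\Theta_X$ the potential of the part of this mass lying in a fixed disc. For a suitable radius the result is a subharmonic function equal to $\Theta_X-\frac{A+4}2\log\jb\zeta+O(1)$. Apply H\"ormander's theorem.

2. Since $Q$ has bounded second derivatives, the mean value inequality gives $|F|\le C\jb\zeta^{-A/2}e^Q$. Put $\phi(t)=\frac1{2\pi\mathrm i}e^{\lambda t^2/4}\int F(\zeta)e^{-\zeta t}d\zeta$ along a vertical line. For $t\le y_*$ take $\re\zeta=\lambda t/2$. For $t>y_*$ move the line to $+\infty$. The factor $\sqrt y$ is harmless because $\phi$ vanishes to high order at $y=0$.

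3. Apply 1.\ with $X\cup\{x\}$ to $g=\chi\Psi_X$, where $\chi$ is a cut-off near $x$. Integrability forces $u$ to vanish on $X\cup\{x\}$, with multiplicities. Apply 2.\ to $g-u$.

4. Take
\begin{equation}\label{hx}
h_x(t)=\frac1{2\pi\mathrm i}\int_{\partial\Omega}\frac{f_\zeta(t)}{\zeta-x}\,\frac{\Psi_X(x)}{\Psi_X(\zeta)}\Big(\frac{x-\zeta_0}{\zeta-\zeta_0}\Big)^Ad\zeta .
\end{equation}
For $t\le y_*$ the residue theorem applies, since $|f_\zeta(t)|\le e^Q$. On $\partial\Omega$ we have $|f_\zeta(t)|e^{-U}=e^{-\frac\lambda4(t-2\re\zeta/\lambda)^2}$, which gives the bound.
\end{proof}

Regard $f$ as a function of $y$. Let $\tilde f$ be an almost analytic extension, supported in $|\im z|\le1$, with $|\bar\partial\tilde f|\le C\|f\|_\nu|\im z|^{\nu-1}\jb{z-y_*}^{-\nu}$. With $\sqrt z$ cut along $\mathbb R_+$, Stokes' formula gives
\begin{equation}\label{HS}
f(y)=\frac1\pi\int\frac{\bar\partial\tilde f(z)}{y-z}d^2z,\qquad
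f^\sharp(y):=\pv\!\int_0^\infty\! f(z)k_z(y)\frac{dz}{\sqrt z}=\mathrm i\!\int\bar\partial\tilde f(z)k_z(y)\frac{d^2z}{\sqrt z}.
\end{equation}
Now $1/(z-y)=(k_z+1)/2z$, and $1/|z|\le Cr^2/y_*$ on $\mathcal D_r$. For large $\nu$, Lemma~\ref{H} therefore gives, in every configuration,
\begin{equation}\label{AP}
|G_1^TH^{-1}G_2|\le C\|f_1\|_\nu\|f_2\|_\nu\qquad\text{for }G_i\in\{\sqrt{y_*}f_i,\ f_i^\sharp\}.
\end{equation}

\subsection{Moving one eigenvalue of $E$}

Fix $t_1,\dots,t_l$, put $\mathsf w(y)=y^{-1/2}\prod_{i\le l}(y_i-y)$, and let $X$ be admissible with $N-l-1$ points. Define
\[
\mathcal T(h)=\int\det[V_X,h](t_{l+1},\dots,t_N)\,\Pf H\prod_{j>l}\mathsf w(y_j)\,dt_j .
\]
For $h=f_x$ the integrand has a constant sign.

\begin{prop}\label{ratio}
Let $l=0$, or $l=1$ and $y_1\ge\Lambda^{-2}$, or let $(t_1,\dots,t_l)$ lie in a fixed compact set of tuples of distinct points. For $x,x'\in[\frac12,\Lambda]\setminus X$,
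\[
|\mathcal T(f_x)/\mathcal T(f_{x'})|\le\Big(\jb x\jb{x'}\prod_{i\le l}\jb{t_i}\Big)^Ce^{\Theta_X(x)-\Theta_X(x')}.
\]
\end{prop}

\begin{proof}
Take $\phi$ for $x'$ and $h=h_x$ from Lemma~\ref{test}, so that $\mathcal T(f_x)=\mathcal T(h)$. Expand the determinant along $h$ and insert
\[
\hat\phi(x')\det[V_X](t_{l+1},\dots,t_{N-1})=\int\phi(t_N)\det[V_X,f_{x'}](t_{l+1},\dots,t_N)\,dt_N .
\]
Replacing $y_j$ by $z$ multiplies $\Pf H$ by $k_z^TH^{-1}e_j$. We obtain
\[
\hat\phi(x')\,\frac{\mathcal T(f_x)}{\mathcal T(f_{x'})}=\E'\big[\big((\sqrt y\,\mathsf wh)^\sharp\big)^TH^{-1}G\big],\qquad G_j=1_{j>l}\frac{\phi(t_j)}{\mathsf w(y_j)},
\]
where $\E'$ refers to the probability measure defined by $\mathcal T(f_{x'})$. For $l=0$ apply \eqref{AP}.

For $l\ge1$ represent $\phi\sqrt y$ by \eqref{HS} and use partial fractions. Besides the vectors $1/(z-y)$ this produces the $e_i$ with $i\le l$, and the vectors
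\[
\Big(\frac{1_{j\ne i}}{y_i-y_j}\Big)_j=\frac{k_\infty-e_i-He_i}{2y_i}.
\]
Since $y_*/y_i\le C\jb{t_i}^3$, Lemma~\ref{H} bounds their pairing with $k_z^TH^{-1}$ by $(r\jb{t_i})^C$ on $\mathcal D_r$. So \eqref{AP} persists with a polynomial loss in the $\jb{t_i}$.
\end{proof}

\section{Eigenvectors and uniform bounds}\label{sec:vectors}

\begin{lem}\label{count}
The $k$-th smallest point $t_{(k)}$ satisfies $\E\sup_ke^{c\sqrt k-t_{(k)}/2}\le C$.
\end{lem}

\begin{proof}
Let $X=E\setminus\{1\}$ and $\mathsf r=\det[V_X,f_{1/2}]/\det[V_X,f_1]>0$. Proposition~\ref{ratio} gives $\E\,\mathsf r\le C$. As a function of one $t_j$, the ratio $\mathsf r$ takes no value twice. Otherwise a non-zero element of the $(N+1)$-dimensional space $V_{E\cup\{1/2\}}$ would have $N+1$ real zeros. Since $\mathsf r\to\infty$ for $t_j\to-\infty$, it is decreasing.

Move the $k$ smallest points up to $t_{(k)}$ and the others, one by one, to $+\infty$. Each of the latter removes the largest remaining eigenvalue from both determinants. Hence
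\[
\mathsf r\ge e^{-t_{(k)}/2}\prod_{a=2}^k\frac{E_a-1/2}{E_a-1}\ge c\,e^{c\sqrt k-t_{(k)}/2}.\qedhere
\]
\end{proof}

Let $E^{(l)}$ be the compression of $E$ to $\{u_1,\dots,u_l\}^\perp$. In passing from $E^{(l-1)}$ to $E^{(l)}$, almost surely every multiplicity drops by one, and one new eigenvalue $x$ appears between any two neighbours $x_-<x_+$. Let $I_l$ be the union of the intervals $(x,x_+)$. Then
\begin{equation}\label{m}
m_l(\zeta):=u_l^*(E^{(l-1)}-\zeta)^{-1}u_l=\frac1{\min E^{(l-1)}-\zeta}\exp\Big(-\int_{I_l}\frac{da}{a-\zeta}\Big).
\end{equation}
Put $\xi_n=|I_l\cap[n-1,n]|$ and $\psi_i=Z_0^{-1/2}u_i$, so that $\varphi=\sum\sigma_i\sqrt{y_i/y_*}\,\psi_i\psi_i^*$.

\begin{lem}\label{vec}
Condition on $t_1,\dots,t_l$ as in Proposition~\ref{ratio}, and write $t=t_l$.
\begin{enumerate}
\item With probability at least $1-Ce^{-c\sqrt{n_0}}$,
\begin{equation}\label{reg}
|\xi_n-\bar\xi_n|\le C(\eta_n+\jb t/n)^{1/2}\quad\text{for all }n\ge n_0 .
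\end{equation}
\item For bounded $t$ and $x_+$, the conditional density of $x$ given $E^{(l-1)}$ is at most $C/(x_+-x_-)$.
\item For $l=1$, $\delta>0$, $p<\infty$ and $s=\min(t_+,\Lambda)$,
\[
\big\|\,\|\Pi_{\le n}\psi_1\|^2\big\|_{L^p}\le C\big(n+\min(|t|,\Lambda)\big)^{\xi_*+\delta}\Big(\frac n{n+s}\Big)^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For a uniform unit vector the residues of \eqref{m} have a Dirichlet law. In terms of one new eigenvalue $x$, the others being fixed, its density is proportional to $|P_X(x)|$ with $X=E^{(l)}\setminus\{x\}$; compare \cite{Bar}. Also $u_l^*Eu_l=\tr E^{(l-1)}-\tr E^{(l)}$. Integrate out the later eigenvalues and eigenvectors. The conditional density of $x$ on $(x_-,x_+)$ is then proportional to $|\mathcal T(f_x)|e^{-xt}$. By Proposition~\ref{ratio} it is proportional to
\begin{equation}\label{dens}
\exp\big(\Theta_X(x)-xt+O(\log\jb x+\log\jb t)\big).
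\end{equation}
For bounded $x,t$ this is comparable to the modulus of a polynomial of bounded degree, which gives 2.

Now insert \eqref{gap}. The logarithm of its main factor has second derivative at most $-cn$ and is maximal at $\bar\xi_n$. The integral of $|\mathsf p|$ over $[0,1]$ is at most $Cd^{-C}$ times its integral over any subinterval of length $d$. So, up to probability $Ce^{-c\sqrt n}$, the point $x$ lies within $C(\eta_n+\jb t/n)^{1/2}$ of the point of $[x_-,x_+]$ closest to $n-\bar\xi_n$. For $n>l+1$, at most $l$ such intervals partition $[n-1,n]$. If every $x$ were this closest point, $\xi_n$ would equal $\bar\xi_n$. This proves 1.

For 3., the modulus and argument of \eqref{m} give
\[
\|\Pi_{\le n}u_1\|^2\le2n\im m_1(\mathrm in)\le C\exp\Big(-\sum_{j>n}\frac{\xi_j}j\Big)\Big(\frac n\Lambda+\sum_j\frac{n(1-\xi_j)}{j^2+n^2}\Big).
\]
The last bracket is bounded. By 1., $\exp\sum_{j>\jb t}|\xi_j-\bar\xi_j|/j$ is at most $Cn_0$ for a random $n_0$ with bounded moments. With Lemma~\ref{U} this proves 3.\ for $s\le2n$.

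Let $s>2n$. For $j\le\min(s,\Lambda/2)$, compare \eqref{dens} with its values on $1-\xi\le1/t$. This gives $\mathbb P(1-\xi_j>r/t)\le t^{Cj}e^{-r}$. So for any $A$, up to probability $s^{-A}$, we have $1-\xi_j\le Cj\log s/s$ for all $j$. Then the last bracket and $\exp(-\sum_{n<j\le s}\xi_j/j)$ are both $O((n/s)\log^2s)$. H\"older's inequality disposes of the exceptional event.
\end{proof}

\begin{prop}\label{moments}
For $m\le n$ and $p<\infty$,
\[
\big\|\,\|\Pi_{\le m}\varphi\Pi_{\le n}\|_{\rm HS}^2\big\|_{L^p}\le C_pm^2n^{2-\alpha/2}.
\]
The contribution of the points with $|t_i|\ge T$ to a fixed entry tends to zero in $L^p$ as $T\to\infty$, uniformly in $\Lambda$.
\end{prop}

\begin{proof}
The points with $y_i<\Lambda^{-2}$ contribute a matrix of norm $O(1/\Lambda)$. Divide the others into $|t|\le1$, dyadic windows $|t|\sim T$, and a last window $t\ge\Lambda$, for which we put $T=\Lambda$. By Lemma~\ref{count} the number $\mathsf n$ of points in a window has $\|\mathsf n\|_{L^p}\le C_pT^2$. For negative $t$ there is an extra factor $e^{-c_pT}$.

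Put $Y_i=(y_i/y_*)\|\Pi_{\le m}\psi_i\|^2\|\Pi_{\le n}\psi_i\|^2$. By Lemma~\ref{signs}, the $2p$-th moment of a window's contribution is at most
\[
C\,\E\Big(\mathsf n^{1/2}\sum Y_i\Big)^p\le C\big(\E\,\mathsf n^{3p-1}\big)^{1/2}\Big(\E\,\mathsf n\cdot\sup_t\E[Y_1^{2p}\,|\,t_1=t]\Big)^{1/2}.
\]
For positive windows, Lemma~\ref{vec} bounds the $p$-th root of this by
$Cm^2n^2\,T^{1+\xi_*+\delta}(n+T)^{\xi_*+\delta-2}$.
For $\delta=\alpha/4$ the exponents add up to $-\alpha/2$. Sum the square roots over dyadic $T$. Negative windows are exponentially summable.
\end{proof}

\section{The limit of the Pfaffian kernel}\label{sec:kernel}

\subsection{A linear problem without cut-off}

Write $V=V_E$ and
\[
\omega(u,v)=\pv\iint_{t,t'<y_*}\frac{y+y'}{2\sqrt{yy'}}\,\frac{u(t)v(t')}{t-t'}\,dt\,dt'=:\int u\tilde v\,dt .
\]
By de Bruijn's formula the integral of \eqref{law} is a multiple of $\Pf\omega|_V$. So $\omega|_V$ is non-degenerate. Let $\mathcal K$ be the inverse form on $V^*$. Perturbing the kernel by a term of rank two and differentiating gives
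\begin{equation}\label{K}
\mathcal K(\ell_1,\ell_2)=\pm2\,\E[G_1^TH^{-1}G_2]\qquad\text{for }\ell_i(u)=\int uG_i\,y^{-1/2}dt .
\end{equation}

For a real datum $\mathbf d=(\phi,h)\in C_c^\infty\times C_c^\infty$ let $w\in h+V$ be the unique function for which $\tilde w-\phi$ annihilates $V$. The form
\[
\mathcal B(\mathbf d',\mathbf d)=\int\phi'w+\int h'(\tilde w-\phi)=\omega(w',w)+\int(\phi'w-\phi w')
\]
is skew; primes here label a second datum. Up to sign and explicit convergent terms, it is $\mathcal K$ evaluated on the functionals $\phi-\omega(\cdot,h)$. By \eqref{AP} and \eqref{K} it is bounded in the norms $\|\cdot\|_\nu$, uniformly in $\Lambda$. Along subsequences, $\mathcal B$, $w$ and $\tilde w$ therefore converge, the last two to tempered distributions.

Let $\Theta=\lim\Theta_E$. The map $\phi\mapsto\hat\phi$ is a Bargmann transform \cite{Fol}. For a suitable measure $d\mathsf m=c\,e^{-2Q_\infty}d^2\zeta$ and real $v$ we have $\int\phi v=\int\hat\phi\,\overline{\hat v}\,d\mathsf m$. Moreover $|\hat v|e^{-Q_\infty}$ grows polynomially for tempered $v$ and decays rapidly for Schwartz $v$. In the limit, with $v=w-h$ and $A$ large, we have:
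\begin{itemize}
\item[(S1)] $|\int g\,\overline{\hat v}\,d\mathsf m|^2\le C\int|\bar\partial g|^2\jb\zeta^Ae^{-2\Theta}$ for all smooth $g$ with $\int|g|^2\jb\zeta^Ae^{-2\Theta}<\infty$.
\item[(S2)] $|(\tilde w-\phi)^\wedge|\le C\jb\zeta^Ce^\Theta$.
\end{itemize}
For (S1) it suffices to take $g$ of compact support. By Lemma~\ref{test}, $g-u$ is the transform of a function annihilating $V$. Pass to a limit of these functions and apply Cauchy--Schwarz to $u$.

For (S2), at finite $\Lambda$ the left side vanishes on $E$. It is at most $C\jb\zeta^Ce^Q$, because $e^{-Q}f_\zeta$ extends from $t\le y_*$ with norm $O(\jb\zeta^C)$. Divide by $\Psi_E\cdot(\zeta-\zeta_0)^A$ and use the maximum principle in $\Omega$.

We call $(w,\tilde w)$ a \emph{finite-energy solution} if it satisfies (S1), (S2) and
\begin{itemize}
\item[(S3)] $\mathcal F=w+\mathrm i\tilde w/\pi$ extends holomorphically to the upper half-plane, with $\iint|\mathcal F'|^2<\infty$.
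\end{itemize}

\begin{lem}\label{energy}
For every subsequential limit, each two-dimensional space of data contains a non-zero datum whose solution has finite energy.
\end{lem}

\begin{proof}
At finite $\Lambda$ choose a unit datum with $\int wy^{-1/2}dt=0$. Then $\omega(tw,w)=0$, and
\[
\mathcal F(z)=\frac{\mathrm i}\pi\sqrt{y_*-z}\int\frac{w(t)\,dt}{\sqrt y\,(z-t)}
\]
has boundary values $w+\mathrm i\tilde w/\pi$ for $t<y_*$ and real ones beyond. The operator $\mathsf E=\partial_t+\lambda t/2$ satisfies $\mathsf Ef_\zeta=\zeta f_\zeta$ and so preserves $V$. Green's formula gives
\[
-\pi\iint|\mathcal F'|^2=\omega(\partial_tw,w)=\omega(\mathsf Ew,w)=\int\tilde w\,\mathsf Eh+\int\phi\,\mathsf E(w-h).
\]
The right side is bounded uniformly in $\Lambda$. Pass to a limit of the unit data.
\end{proof}

\subsection{Uniqueness}

\begin{lem}\label{flux}
A finite-energy solution satisfies $\int\phi w+\int h(\tilde w-\phi)\le0$. If $\phi=h=0$, it vanishes.
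\end{lem}

\begin{proof}
Call a transform \emph{negligible} in a cone if its product with $e^{-Q_\infty}$ decays rapidly there. By (S2) and Lemma~\ref{Theta}, $\hat{\tilde w}$ is negligible in a cone about $\mathbb R_+$. The normalised reproducing kernel $\mathsf k_z$ of $d\mathsf m$ has $|\mathsf k_z(\zeta)|e^{-Q_\infty(\zeta)}=e^{-|\zeta-z|^2/2\lambda}$. Apply (S1) to $\mathsf k_z$ cut off at distance $|z|/2$ from $z$. This shows that $\hat v$, hence $\hat w$, is negligible in $|\arg(-z)|\le\pi/4$.

By (S3), each of $w,\tilde w$ is the sum of an $H^{1/2}$ function and a tempered distribution with bounded spectrum. Outside the two cones, where $|\zeta|\le C|\im\zeta|$, both transforms thus lie in $L^2(\jb\zeta d\mathsf m)$. Consequently $\int\jb\zeta|\hat w\hat{\tilde w}|\,d\mathsf m<\infty$.

\emph{Orthogonality.} Let $F$ be entire with $|F|\le C\jb\zeta^Ce^\Theta$ and $\int|F\hat v|\,d\mathsf m<\infty$. We claim that
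\begin{equation}\label{orth}
\int F\,\overline{\hat v}\,d\mathsf m=0 .
\end{equation}
Apply (S1) to $g=(F-\chi\,\mathsf p\,\mathsf k_{-r})(1+\zeta/r)^{-A'}$, with $A'$ large. Here $\mathsf p$ is the Taylor polynomial of $F/\mathsf k_{-r}$ that removes the pole. The cut-off $\chi$ equals $1$ on $|\zeta+r|\le r/4$ and is supported in $|\zeta+r|\le r/2$. As $r\to\infty$ the right side of (S1) is exponentially small. The support of $\chi$ contributes $o(1)$ to the left side, since $\hat v$ is negligible there. Elsewhere dominated convergence gives \eqref{orth}.

\emph{Asymptotics.} Write $\hat{\mathcal F}(\zeta)=c\,e^{\zeta^2/\lambda}\mathcal G(2\zeta/\lambda)$, so that $\mathcal G$ is a Gaussian average of real translates of $\mathcal F$. By (S3), $\mathcal G=O(\log\jb z)$ in the closed upper half-plane, and $\mathcal F-\mathcal G=O(1/\im z)$. On the real axis $\re\mathcal G$ decays rapidly at $-\infty$ and $\im\mathcal G$ at $+\infty$, together with their derivatives. So $\im(\sqrt z\,\mathcal G)$ decays rapidly at both ends. The Schwarz formula gives
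\[
\sqrt z\,\mathcal G(z)=\kappa+O(1/|z|),\qquad\kappa\in\mathbb R .
\]

\emph{The inequality.} By \eqref{orth} with $F=(\tilde w-\phi)^\wedge$, the quantity in the lemma equals $\int\hat{\tilde w}\,\overline{\hat w}\,d\mathsf m$. We have $w\tilde w=\frac\pi2\im\mathcal F^2$. Plancherel's formula in $\im\zeta$ therefore turns the integral into $\frac\pi2\int_{\mathbb R}\im\mathcal G_2$, where $\mathcal G_2$ is a Gaussian average of translates of $\mathcal F^2$. By Poisson's formula this is
\[
\lim_{r\to\infty}\tfrac{\pi^2}2\,r\im\mathcal G_2(\mathrm ir)=-\tfrac{\pi^2}2\kappa^2\le0 .
\]

\emph{The homogeneous case.} Now $\kappa=0$. Hence $|\hat{\mathcal F}|e^{-Q_\infty}\le C\jb\zeta^{-3/2}e^{-(\im\zeta)^2/\lambda}$ for $\im\zeta\ge0$. In each cone one of $\hat w,\hat{\tilde w}$ is negligible, and both are real on the real axis. So both lie in $L^2(\jb\zeta d\mathsf m)$, that is, $\mathcal F\in H^{1/2}\cap L^2(\jb tdt)$. Cauchy's theorem gives $\int t\mathcal F^2dt=0$. Then \eqref{orth} with $F=\zeta\hat{\tilde w}$ reads
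\[
0=\int\tilde w\,\mathsf Ew=-\pi\iint|\mathcal F'|^2 .
\]
Thus $\mathcal F$ is constant, and being square integrable it is zero.
\end{proof}

\begin{prop}\label{kernel}
There is exactly one skew form $\mathcal B$ with the property in Lemma~\ref{energy}, and the forms at finite $\Lambda$ converge to it. Moreover $\mathcal K(\ell_1,\ell_2)$ converges if each $\ell_i$ is one of the following:
\begin{enumerate}
\item $u\mapsto\int ug_\Lambda\sqrt{y_*/y}\,dt$ or $\omega(\cdot,g_\Lambda)$, with $g_\Lambda$ convergent in $\|\cdot\|_\nu$;
\item the coefficient of a fixed basis vector $t^jf_n$;
\item $\delta_t$, $\delta_t'$ or $\omega(\cdot,\delta_t)$, with bounds that are locally uniform in $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal B_1,\mathcal B_2$ be two such forms. In a given plane of data, let $\mathbf d_i\ne0$ have a finite-energy solution for $\mathcal B_i$. If $\mathbf d_1,\mathbf d_2$ are proportional, Lemma~\ref{flux} gives $\mathcal B_1(\cdot,\mathbf d_1)=\mathcal B_2(\cdot,\mathbf d_1)$. If not, apply it to linear combinations of the two solutions:
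\[
s_1s_2\big(\mathcal B_1(\mathbf d_2,\mathbf d_1)+\mathcal B_2(\mathbf d_1,\mathbf d_2)\big)\le0\quad\text{for all real }s_1,s_2 .
\]
In both cases the skew forms agree on the plane. This proves uniqueness and convergence. Type 1 follows by \eqref{AP} and density.

For type 2, let $g$ be a cut-off polynomial with the required jet at $n$. For a distribution $\phi$ of compact support let $g=\chi\hat\phi$, where $\chi=1$ on $\Gamma_1$ and $\chi=0$ off $\Gamma_2$. Since $U\ge c|\zeta|^2-C$ on $\Gamma_2$, Lemma~\ref{test} applies with uniform bounds. It represents either functional on $V$ by functions bounded in $\|\cdot\|_{\nu+1}$. The transforms of two limit points of these functions differ by an entire function to which (S1) applies. So they act identically on every limit $v$.

Finally choose $h\in C_c^\infty$, convergent with $\Lambda$, such that many moments of $y^{-1/2}(\delta_t-h)$ vanish. Then $\omega(\cdot,\delta_t-h)$ is the sum of a convergent distribution of compact support and a functional of type 1.
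\end{proof}

\section{Convergence of the field}\label{sec:field}

\begin{lem}\label{GT}
For each $k$, the intensity of $(t_l,\sigma_l,E^{(l)})_{l\le k}$, summed over ordered $k$-tuples of labels, converges weakly over compact sets of distinct $t_l$. Here spectra carry the topology of convergence of each eigenvalue. The pair intensity of the $t_i$ is locally bounded, uniformly in $\Lambda$.
\end{lem}

\begin{proof}
Let $\chi_1,\dots,\chi_k$ be smooth and positive, and equal to $1$ on $[n,\infty)$. Put
\[
\mathsf L_\chi=\chi_k^{-1}(\partial_x-t_k)\cdots\chi_1^{-1}(\partial_x-t_1).
\]
Let $g_x(t)$ solve $\mathsf L_\chi g_x=\mathsf L_1f_x$, with $g_x=f_x$ for $x\ge n$. We claim that
\begin{equation}\label{laplace}
\E\Big[\prod_{l\le k}\det\chi_l(E^{(l)})\,\Big|\,t_1,\dots,t_N\Big]=\frac{\det(g_{E_a}(t_j))}{\det(f_{E_a}(t_j))}.
\end{equation}
By continuity we may take $E$ simple. Then the interlacing spectra have density proportional to $\det(f_{E^{(k)}_a}(t_j))_{j>k}\prod_le^{t_l(\tr E^{(l-1)}-\tr E^{(l)})}$. Integrating out level $l$ adds a column $e^{t_lx}$ to the determinant and applies $(\partial_x-t_l)^{-1}\chi_l$ to the other columns. The constants of integration are immaterial. This gives \eqref{laplace}.

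So $V$ is replaced by a space in which finitely many basis vectors are changed. They become superpositions of the $f_x$, $1\le x\le n$, and their $x$-derivatives, with coefficients independent of $\Lambda$. Modulo the unchanged vectors we may replace $f_x$ by $h_x$ from \eqref{hx}, with $X=E\cap(n,\infty)$. These $h_x$ are analytic in $x$, and they converge in $\|\cdot\|_\nu$ by Lemmas~\ref{U} and~\ref{Theta}. The new basis is therefore the image of the old one under
\[
\mathsf A=1+\sum_ch_c\otimes\ell_c ,
\]
a finite sum with convergent $h_c$ and with $\ell_c$ of type 2.

Apply de Bruijn's formula to \eqref{schur}, after adding point masses $s_l$ at the $(t_l,\sigma_l)$ to the reference measure. The intensity weighted by \eqref{laplace} is the coefficient of $s_1\cdots s_k$ in $\Pf\omega_s(\mathsf A\cdot,\mathsf A\cdot)/\Pf\omega$, where
\begin{gather*}
\omega_s=\omega+\sum_ls_l\,\omega(\cdot,\delta_{t_l})\wedge\delta_{t_l}+\sum_{l<j}s_ls_j\kappa_{lj}\,\delta_{t_l}\wedge\delta_{t_j},\\
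\kappa_{lj}=\frac{(x_l-x_j)^2}{2\sqrt{y_ly_j}\,(t_l-t_j)}\longrightarrow\frac{1-\sigma_l\sigma_j}{t_l-t_j}.
\end{gather*}
This is a perturbation of $\omega$ of fixed finite rank. The ratio is thus a fixed polynomial in convergent numbers and in values of $\mathcal K$ covered by Proposition~\ref{kernel}. Hence it converges, with locally uniform bounds. These Laplace functionals determine the laws of the spectra.

For $\chi_l=1$ we obtain Pfaffian correlation functions. For $k=2$ their only possibly singular term is $\kappa_{12}\mathcal K(\delta_{t_1},\delta_{t_2})$. It is bounded, because $\mathcal K$ is skew and $\mathcal K(\delta_{t_1},\delta'_t)$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts 1 and 2]
We first add $\psi_1,\dots,\psi_k$ to Lemma~\ref{GT}. Use Skorokhod's representation and Lemma~\ref{vec}, which passes from $l$-tuples to $k$-tuples by Lemma~\ref{count} and Cauchy--Schwarz. We may then assume that the spectra converge, that distinct eigenvalues remain distinct in the limit, and that \eqref{reg} holds with a fixed $n_0$.

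By unitary invariance,
\[
\psi_l=\sum_x\sqrt{q_x}\,\theta_x .
\]
Here $x$ runs through the distinct eigenvalues of $E^{(l-1)}$, and $-q_x$ is the residue of $m_l/Z_0$ at $x$. Given all spectra and $u_1,\dots,u_{l-1}$, the $\theta_x$ are independent uniform unit vectors in the eigenspaces.

By \eqref{m} and \eqref{reg}, $m_l/Z_0$ converges to a function determined by the limit spectra, and so does each $q_x$. To bound $q_x\le|m_l(x+\mathrm i)|/Z_0$, use $\xi_n\le\frac12+\frac\alpha4$ to the left of $x$, which holds with boundedly many exceptions. Use $\xi_n\ge0$ on $[x,2x]$ and \eqref{reg} beyond. This gives
\begin{equation}\label{qx}
q_x\le Cx^{-1+\frac12+\frac\alpha4+\xi_*}=Cx^{-\alpha/4}.
\end{equation}

Let $\mathcal R_l=(E^{(l)}-\mathrm i)^{-1}$, extended by zero to $\ell^2$. Clearly $\mathcal R_0$ converges in norm. Suppose that $\mathcal R_{l-1}$ does. Then its spectral projections converge, and the $\theta_x$ can be coupled so that they converge. The terms $x>n$ contribute at most $\max_{x>n}q_x$ to the variance of a component of $\psi_l$. Hence each component converges in probability. By \eqref{qx}, $\mathcal R_{l-1}\psi_l$ and $\mathcal R_{l-1}^*\psi_l$ converge in $\ell^2$. Therefore
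\[
\mathcal R_l=\mathcal R_{l-1}-\frac{\mathcal R_{l-1}\psi_l\psi_l^*\mathcal R_{l-1}}{m_l(\mathrm i)/Z_0}
\]
converges in norm. This completes the induction.

Nearly coinciding $t_i$ contribute little, by Lemma~\ref{count} and the bound on the pair intensity. So all moments of $Y=\sum_ig(t_i,\sigma_i,\psi_i)$ converge, for every bounded continuous $g\ge0$ with bounded support in $t$. Lemma~\ref{count} gives $\E e^{c\sqrt Y}\le C$. By Hardy's criterion, a law on $\mathbb R_+$ with this property is determined by its moments \cite{SL}. Hence the marked point process converges in law. Proposition~\ref{moments} removes the cut-off in $t$ and gives uniform integrability.
\end{proof}

\section{Schwinger-Dyson equations and non-triviality}\label{sec:SD}

We use the Ward-Takahashi identity of \cite{DGMR}. Let $M=\Phi^2$, and let $\delta_{ae}$ be the derivation with $\delta_{ae}\Phi=[e_ae_e^*,\Phi]$. Then
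\begin{equation}\label{WT}
(E_a-E_e)\,\E[M_{ea}F]=\E[\delta_{ae}F],
\end{equation}
also conditionally on the spectrum.

Let $A,B$ be functions of $\Phi$. Let $b$, $d$ and all indices occurring in $F$ lie outside $\mathcal H_n$. Apply \eqref{WT} to the entries of $[M,\Pi_n]$. The generic terms cancel, and we are left with
\begin{multline}\label{comm}
\E[(A[M,\Pi_n]B)_{db}F]=\sum_{a\in\mathcal H_n}\E\Big[\frac{A_{aa}B_{db}F}{E_a-E_d}-\frac{A_{db}B_{aa}F}{E_a-E_b}\\
+\sum_{e\notin\mathcal H_n}\frac{A_{de}B_{ab}\,\delta_{ae}F+A_{da}B_{eb}\,\delta_{ea}F}{E_a-E_e}\Big].
\end{multline}
Taking eigenprojections for $A$ and $B$ gives, for $m\ne n$ and at fixed spectrum, a relation of the kind found in \cite{EP}:
\begin{multline}\label{two}
(n-m)(y_i-y_j)\,\E[(\psi_i^*\Pi_n\psi_j)(\psi_j^*\Pi_m\psi_i)]\\
=\E\big[\|\Pi_n\psi_i\|^2\|\Pi_m\psi_j\|^2-\|\Pi_n\psi_j\|^2\|\Pi_m\psi_i\|^2\big].
\end{multline}
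Write $G_{ab}=\lim\E|\varphi_{ab}|^2$ for $a\ne b$. It depends only on $E_a$ and $E_b$.

\begin{lem}\label{nonzero}
$G_{1b}>0$ for all levels $E_b\ge2$, with at most one exception.
\end{lem}

\begin{proof}
The limit of $\mathcal K$ does not vanish on $C_c^\infty\times C_c^\infty$. Otherwise $w=0$ for all data $(\phi,0)$. For a finite-energy solution $\tilde w$ would then be constant, hence zero by (S2), and so $\hat\phi(1)=\hat\phi(2)=0$. This contradicts Lemma~\ref{energy} for a suitable plane.

By \eqref{K}, $\mathcal K(\phi_1,\phi_2)=\pm\E\sum_{i,j}\phi_1(t_i)\phi_2(t_j)c_{ij}(t_i-t_j)$. Use Lemma~\ref{count} and $|c_{ij}|\le1$. With probability at least $c$ there is then a pair with $|t_i|,|t_j|\le C$ and $|c_{ij}|,|t_i-t_j|\ge c$. Select such a pair as a function of the $t$'s and work on this event. By Lemma~\ref{vec} and \eqref{m}, each $\|\Pi_n\psi_i\|$ and $\|\Pi_n\psi_j\|$ has bounded moments and is bounded away from zero in probability.

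Suppose that $G_{1b}=0$ on two levels $m\ne n$. Lemma~\ref{signs} gives
\[
\psi_i(b)\overline{\psi_i(1)}-\psi_j(b)\overline{\psi_j(1)}\to0
\]
in probability on both levels. So $\psi_i$ and $\psi_j$ become proportional on $\mathcal H_m\oplus\mathcal H_n$. Divide \eqref{two} by $y_i-y_j$ and average over the event. The right side tends to zero and the left side does not, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part 3]
Let $a=1$, let $a,b,c,d$ be distinct, and put
\[
W_{abcd}=\E[\varphi_{ab}\varphi_{bc}\varphi_{cd}\varphi_{da}],\quad T_{abc|d}=\E[\varphi_{ab}\varphi_{bc}\varphi_{ca}\varphi_{dd}],\quad S_{ab|cd}=\E|\varphi_{ab}\varphi_{cd}|^2 .
\]
In \eqref{comm} take $A=B=\Phi$ and $F=\Phi_{bc}\Phi_{cd}$. Eliminate $\Phi^3$ on the left by integration by parts. The result is a relation of the type derived in \cite{GW12}:
\begin{equation}\label{four}
\frac{E_b-E_d}\lambda W_{abcd}=\frac{S_{ad|bc}-S_{ab|cd}}{E_a-E_c}+\frac{T_{acd|b}-T_{bcd|a}}{E_a-E_b}+\frac{T_{bcd|a}-T_{abc|d}}{E_a-E_d}.
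\end{equation}
Next multiply $[\Phi,M]_{aa}=0$ by $\Phi_{ab}\Phi_{bc}\Phi_{ca}$ and use \eqref{WT}:
\begin{equation}\label{three}
\sum_{e\ne a}\frac{W_{aebc}-W_{abce}}{E_a-E_e}+(S_{ab|ac}-T_{abc|a})\Big(\frac1{E_a-E_b}-\frac1{E_a-E_c}\Big)=0 .
\end{equation}
Both relations are homogeneous in $\varphi$ and contain no counterterm. By \eqref{four} and Proposition~\ref{moments}, the terms of \eqref{three} with $n\le E_e<2n$ add up to $O(n^{-\alpha/4})$, uniformly in $\Lambda$. So both relations hold in the limit.

Suppose the connected 4-point function of the limit vanishes. The measure is even and invariant under conjugation by diagonal unitaries. Hence \eqref{four} reduces to $G_{ad}G_{bc}=G_{ab}G_{cd}$. Among the indices with $G_{ab}>0$ we therefore have $G_{bc}=\kappa G_{ab}G_{ac}$ for a constant $\kappa$. In \eqref{three} only $e=b$ and $e=c$ survive, and it becomes
\[
\frac{\kappa G_{ab}-1}{E_b-1}=\frac{\kappa G_{ac}-1}{E_c-1}.
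\]
By Lemma~\ref{nonzero} this holds on all levels but at most one. By Proposition~\ref{moments}, $G_{ab}\to0$ along a sequence of levels. So the common value is zero and $\kappa G_{ab}=1$ on these levels, which is absurd.
\end{proof}

\section{From matrices to Moyal space}

With $\Theta^2=-\theta^2$, the self-dual action on four-dimensional Moyal space is
\[
\int_{\mathbb R^4}\frac{dx}{(8\pi)^2}\Big(\frac Z2\,\phi\big(-\Delta+4\|\Theta^{-1}x\|^2+M_0^2\big)\phi+\frac{Z^2\lambda}4\phi^{\star4}\Big),
\]
where $\Theta$ now denotes the deformation matrix. In the matrix basis \cite{GW04,SWW} it takes the form \eqref{action}, up to a constant. The matrix of $\phi$ is $(4/\theta)^{1/2}\varphi$, and $M_0^2=-4\lambda y_*/\theta$. Matrices with polynomially bounded entries correspond to tempered distributions \cite{GV}. By Proposition~\ref{moments}, Theorem~\ref{main} therefore gives convergence to a non-Gaussian probability measure on real $\mathcal S'(\mathbb R^4)$, for every $0<\theta<\infty$.

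\section{Summary}

The real self-dual $\Phi^4_4$ model has a unique interacting ultraviolet limit for every $0<\lambda<1/\pi$, on both sides of the critical mass and at it. The planar counterterms suffice for the full measure. The bare coupling reappears unchanged in the identity \eqref{four} for the limit. All sequences of bare masses with $\tau=\infty$ give the same theory.

We have not shown that the limit has the renormalised perturbation series as its asymptotic expansion, nor that different mass parameters give different measures. The name ``ordered phase'' refers only to the range $y_*>y_c$; the measures remain even. The endpoint $\lambda=1/\pi$, odd $N$, the model away from self-duality and reflection positivity are not treated.

\end{document}
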